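\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheoremstyle{bare}{}{}{\normalfont}{}{\bfseries}{}{0em}{\thmnumber{#2}. }
\theoremstyle{bare}
\newtheorem{para}[theorem]{}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
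\newcommand{\HOM}{\mathcal{HOM}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\pp}{\mathfrak{p}}

\title{The morphisms of (co)homological descent\\ for quasi-coherent complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}

We determine the morphisms of cohomological descent for unbounded quasi-coherent complexes. Such descent is always effective and universal, and it is equivalent to a nilpotence property of the fiber of $\OO_X\to f_*\OO_Y$. Over a quasi-excellent scheme of finite dimension, cohomological and homological descent both hold precisely for the universally submersive morphisms. No flatness or finite type hypothesis is needed. Over a perfect scheme of finite valuative dimension, cohomological descent holds precisely for the arc-covers. If ordinary fiber products are used instead of derived ones, then complexes bounded above descend universally precisely along the pure maps, whereas unbounded complexes need not.

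\section*{Introduction}

\subsection*{Descent for the six operations}

Let $f\colon Y\to X$ be a morphism of spaces carrying a six-functor-formalism $\D$, and let $\pi\colon Y_\bullet\to X$ be its \v{C}ech nerve. H\"ormann's theory of (co)homological descent \cite{Hor17} is organized around two questions. For \v{C}ech nerves they read as follows.

\begin{enumerate}
\item[Q1:] (\emph{Weak descent}.) Is the morphism
\[ M\to\lim_{\Delta}\pi_{n*}\pi_n^*M,\qquad\text{resp.}\qquad \colim_{\Delta^{\mathrm{op}}}\pi_{n!}\pi_n^!M\to M, \]
an isomorphism for every $M\in\D(X)$?
\item[Q2:] (\emph{Strong descent}.) Is $\D(X)$ the limit of the categories $\D(Y_n)$ along the $*$-pull-backs, resp.\@ along the $!$-pull-backs?
\end{enumerate}

The first variant of each question is called cohomological and the second homological. The main theorems of \cite{Hor17} give sufficient conditions. Such conditions are the input for every extension of the six operations to stacks \cite{Hor22, Sch, HM24}, and they decide how far the extension reaches. One would therefore like to know \emph{all} morphisms of descent.

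In this article we find them for the formalism $\D=\D_{qc}$ of unbounded quasi-coherent complexes on quasi-compact and quasi-separated (qcqs) schemes. Here $f_!=f_*$, the functor $f^!$ is its right adjoint, and fiber products are derived, so that base change holds.

\subsection*{Earlier results}

For modules the answer is classical. A ring homomorphism is of descent if and only if it is of effective descent, if and only if it is pure, i.e.\@ universally injective. This is due to Olivier \cite{Oli70}; see also \cite{JT84, Mes00}. For torsion \'etale cohomology, Bhatt and Mathew \cite{BM21} proved descent along all arc-covers, a class defined by a topological condition. For triangulated categories without enhancement, descent amounts to a splitting condition \cite{Ela11, Bal12}.

For $\D_{qc}$, strong cohomological descent is known for faithfully flat morphisms \cite[Appendix D.6]{SAG}, for $h$-covers of Noetherian schemes \cite{HLP23, BS17}, and for the descendable morphisms of Mathew \cite{Mat16}. Descendability characterizes \emph{homological} descent; this goes back to Clausen and Scholze \cite{CS}, cf.\@ \cite{Sch, HM24}. It does not characterize cohomological descent, because faithfully flat maps need not be descendable \cite{Aok24, Zel24}. We are not aware of an earlier necessary and sufficient condition for cohomological descent, or of a geometric description of either class.

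\subsection*{Nilpotence and submersions}

Let $I$ be the fiber of $\OO_X\to f_*\OO_Y$. A morphism of complexes is a \emph{phantom} if its composition with every morphism from a perfect complex is zero. Our first result is the derived counterpart of Olivier's theorem.

\medskip\noindent{\bf Main Theorem \ref{MAINRIGHT}.} \emph{For any morphism $f$ of qcqs schemes, weak cohomological descent implies strong cohomological descent, also after any base change. It holds if and only if $I^{\otimes n}\to\OO_X$ is a phantom for some $n$.}\medskip

This criterion passes to limits of morphisms, provided that $n$ stays bounded. Over a reasonable base we show that $n$ has a bound which depends only on the base. Descent then becomes a topological property.

\medskip\noindent{\bf Main Theorem \ref{MAINEXC}.} \emph{Let $X$ be quasi-excellent of finite dimension, and let $Y$ be qcqs. Then $f\colon Y\to X$ is of weak or strong, cohomological or homological descent, in any of the four senses, if and only if it is universally submersive.}\medskip

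In other words, over such a base $\D_{qc}$ descends along all $v$-covers and along nothing else. This includes, for instance, absolute integral closures and covers by products of valuation rings. Neither hypothesis on $X$ can be dropped (\ref{EXDIM}, \ref{EXHOCHSTER}). There is also a non-Noetherian version.

\medskip\noindent{\bf Main Theorem \ref{MAINPERF}.} \emph{Let $X$ be a perfect qcqs scheme of finite valuative dimension, and let $Y$ be qcqs. Then $f\colon Y\to X$ is of weak or strong cohomological descent if and only if it is an arc-cover.}\medskip

The sites in \cite{Hor17} are typically ordinary categories, so it is natural to consider \v{C}ech nerves formed with ordinary fiber products as well. For affine schemes we show that universal weak descent is then equivalent to purity, and that it implies strong descent for complexes bounded above (Theorem~\ref{THMPURE}). For unbounded complexes the answers to Q1 and Q2 differ, already for $k[x^2,xy,y^2]\subset k[x,y]$ (Example~\ref{EXPERIODIC}).

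\subsection*{Overview}

In section \ref{SECNIL} we prove the nilpotence criterion for any formalism with base change whose compact objects generate and coincide with the dualizable ones. The use of direct sums to obtain uniformity is a variant of an argument of Emmanouil \cite{Emm96}. The calculus of composites of phantoms is that of \cite{Chr98}.

In section \ref{SECGEO} we estimate the exponent $n$. The deep inputs are the derived direct summand theorem of Bhatt and the local uniformization theorem of Gabber, which we quote. The idea of combining Gabber's theorem with descendability is due to Aoki \cite{Aok21}, and a related use of it appears in \cite{MMRS}. Section \ref{SECORD} treats ordinary fiber products.

We do not treat unbounded hypercovers, nor formalisms, such as \'etale sheaves, in which compact objects need not be dualizable.

\section*{Notation}

We use stable $\infty$-categories rather than derivators. Functors, limits and colimits are derived, and $\Hom$ denotes morphisms in the homotopy category. We write $\one$ for a monoidal unit and $H^0(M):=\Hom(\one,M)$. The limit of a cosimplicial object is denoted by $\Tot$, and its $a$-th partial totalization by $\Tot_a$.

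A morphism $Y\to X$ of qcqs schemes is a {\bf $v$-cover} if every morphism $\Spec V\to X$, with $V$ a valuation ring, lifts to $Y$ after a faithfully flat extension of valuation rings. It is an {\bf arc-cover} if this holds for all $V$ of rank $\le1$. For derived $Y$ these conditions refer to the underlying ordinary scheme. If $X$ is Noetherian, both are equivalent to universal submersiveness \cite[\S2]{Ryd10}, \cite[\S2]{BM21}, and a $v$-cover of finite type is called an {\bf $h$-cover}. Quasi-excellent and regular schemes are Noetherian by convention.

\section{Nilpotence}\label{SECNIL}

\subsection{The setting}

\begin{para}\label{SETTING}
Let $\mathcal S$ be an $\infty$-category with fiber products. Let $X\mapsto\D(X)$, $f\mapsto f^*$, be a contravariant functor from $\mathcal S$ to presentably symmetric monoidal stable $\infty$-categories. We assume:
\begin{itemize}
\item[(D1)] Each $\D(X)$ is compactly generated, and its compact objects are precisely the dualizable ones.
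\item[(D2)] The right adjoints $f_*$ satisfy base change for all Cartesian squares.
\end{itemize}
By (D1), $f_*$ commutes with colimits and satisfies the projection formula. It has a right adjoint $f^!$, and $f_*f^!=\HOM(f_*\one,-)$, cf.\@ \cite{BDS16}. We put $f_!:=f_*$. The main example is $\D_{qc}$ on qcqs derived schemes \cite[\S3.4, \S9.6]{SAG}.
\end{para}

\begin{definition}
A morphism $f$ is of {\bf weak} (resp.\@ {\bf strong}) {\bf (co)homological descent} if the corresponding variant of Q1 (resp.\@ Q2) has a positive answer.
\end{definition}

Weak descent says that the comparison functor $\D(X)\to\lim\D(Y_\bullet)$ is fully faithful. It is therefore implied by strong descent.

\begin{para}\label{PARADAMS}
Fix $f\colon Y\to X$. Put $\A:=f_*\one$ and $I:=\fib(\one\to\A)$. Let $\xi\colon I\to\one$ be the canonical morphism and $\xi_n\colon I^{\otimes n}\to\one$ its $n$-th tensor power. By (D2) and the projection formula,
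\[ \pi_{\bullet*}\pi_\bullet^*M\cong M\otimes\A^{\otimes(\bullet+1)},\qquad \pi_{\bullet!}\pi_\bullet^!M\cong\HOM(\A^{\otimes(\bullet+1)},M). \]
The fibers of the morphisms $\one\to\Tot_{n-1}\A^{\otimes(\bullet+1)}$ form the tower $(I^{\otimes n})_n$, with transition morphisms induced by $\xi$ \cite[\S2]{MNN17}. Hence weak cohomological, resp.\@ homological, descent means that for all $M$
\begin{equation}\label{EQWEAK}
\lim_n\,(M\otimes I^{\otimes n})=0,\qquad\text{resp.}\qquad\colim_n\HOM(I^{\otimes n},M)=0.
\end{equation}
\end{para}

\subsection{Phantoms and two indices}

\begin{definition}
A morphism $\varphi$ in $\D(X)$ is a {\bf phantom} if $\Hom(P,\varphi)=0$ for every compact object $P$.
\end{definition}

\begin{lemma}\label{LEMPH}
A morphism $\varphi$ is a phantom if and only if $H^0(M\otimes\varphi)=0$ for all $M$. The functors $M\otimes-$, $f^*$ and $f_*$ preserve phantoms.
\end{lemma}
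\begin{proof}
Every $M$ is a filtered colimit of duals of compact objects, and $H^0$ commutes with filtered colimits. This proves the first assertion and the claim for $M\otimes-$. For $f^*$ use $H^0(N\otimes f^*\varphi)=H^0(f_*N\otimes\varphi)$. For $f_*$ use that $f^*$ preserves compact objects.
\end{proof}

\begin{proposition}\label{PROPTOWER}
For a tower $\cdots\to J_1\to J_0$ in $\D(X)$ the following are equivalent:
\begin{enumerate}
\item $\lim_k(M\otimes J_k)=0$ for all $M$.
\item For every $k$ there is $l\ge k$ such that $J_l\to J_k$ is a phantom.
\end{enumerate}
\end{proposition}
\begin{proof}
Assume 2. For compact $P$ the tower of groups $\Hom(P,M\otimes J_k)$ is pro-zero. The Milnor sequence gives $\Hom(P,\lim M\otimes J_k)=0$, whence 1.

Assume 1., and suppose that 2.\@ fails, without loss of generality for $k=0$. By Lemma~\ref{LEMPH} we find, for each $l$, an object $M_l$ and an element $x_l\in H^0(M_l\otimes J_l)$ whose image in $H^0(M_l\otimes J_0)$ is non-zero. Put
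\[ G_{k,l}:=H^0(M_l\otimes J_k),\qquad G_k:=\bigoplus_lG_{k,l}=H^0\Big(\bigoplus_lM_l\otimes J_k\Big), \]
and let $s$ denote the shift given by the transition maps. Apply 1.\@ to $\bigoplus_lM_l$ and to each $M_l$. It shows that $1-s$ is bijective on $\prod_kG_k$ and on each $\prod_kG_{k,l}$.

Regard $x=(x_k)_k$ as an element of $\prod_kG_k$, via $G_{k,k}\subset G_k$, and solve $(1-s)y=x$. The projection of $x$ to $\prod_kG_{k,l}$ has the single entry $x_l$. Its unique preimage under $1-s$ is $x_l+sx_l+\dots+s^lx_l$. Hence the $l$-th component of $y_0\in\bigoplus_lG_{0,l}$ is the image of $x_l$. This is non-zero for every $l$, which is impossible in a direct sum.
\end{proof}

\begin{definition}
The {\bf cohomological index} $\nu(f)$ is the least $n\ge1$ such that $\xi_n$ is a phantom. The {\bf homological index} $\delta(f)$ is the least $n\ge1$ such that $\xi_n=0$. If there is no such $n$, the index is $\infty$.
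\end{definition}

Clearly $\nu(f)\le\delta(f)$. Finiteness of $\delta(f)$ is descendability in the sense of \cite{Mat16}, and $\delta$ is the index of \cite[\S11]{BS17}.

\begin{lemma}\label{LEMINDEX}
\begin{enumerate}
\item $\nu(f)\le n$ if and only if every composite $\varphi_n\circ\dots\circ\varphi_1$, with all $f^*\varphi_i$ phantoms, is a phantom.
\item $\delta(f)\le n$ if and only if every composite $\varphi_n\circ\dots\circ\varphi_1$, with all $f^*\varphi_i=0$, is zero.
\item For composable morphisms, $\nu(f)\le\nu(fg)\le\nu(f)\nu(g)$. For a base change $f'$ of $f$, $\nu(f')\le\nu(f)$. The same holds for $\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
The counit splits $\one\to f^*\A$, so $f^*\xi=0$. Thus $\xi_n$ is a composite of $n$ morphisms killed by $f^*$. This proves the two ``if'' assertions.

Conversely, let $\varphi_j\colon E_{j-1}\to E_j$ be as in 1., and let $P\to E_0$ be a morphism with $P$ compact. We show by induction that the composite $P\to E_j$ lifts to $I^{\otimes j}\otimes E_j$. Given such a lift, the composite
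\[ P\to I^{\otimes j}\otimes E_j\to I^{\otimes j}\otimes E_{j+1}\to\A\otimes I^{\otimes j}\otimes E_{j+1} \]
factors through $\A\otimes I^{\otimes j}\otimes\varphi_{j+1}$. The latter is a phantom, since $\A\otimes\varphi_{j+1}=f_*f^*\varphi_{j+1}$ is one. So the composite vanishes, and we obtain the next lift. Finally $P\to E_n$ factors through the phantom $\xi_n\otimes E_n$ and is zero. For 2.\@ use the same induction with $P=E_0$.

The inequalities for $fg$ follow from 1.\@ and 2., since pull-backs preserve phantoms. By (D2), the morphism $\xi_n$ for $f'$ is the pull-back of that for $f$.
\end{proof}

\subsection{Weak and strong descent}

\begin{maintheorem}[right]\label{MAINRIGHT}
In the setting of \ref{SETTING} the following are equivalent:
\begin{enumerate}
\item $f$ is of weak cohomological descent.
\item $f$ is of strong cohomological descent.
\item Every base change of $f$ is of strong cohomological descent.
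\item $\nu(f)<\infty$.
\end{enumerate}
\end{maintheorem}

We need a way to express rapid convergence of a totalization without mentioning its limit. For a cosimplicial object $M^\bullet$ and $a\le b$ put
\[ T_{a,b}:=\fib(\Tot_bM^\bullet\to\Tot_aM^\bullet), \]
and let $\theta\colon T_{a+1,b+1}\to T_{a,b}$ be the natural morphism. Any exact functor commutes with this construction.

\begin{lemma}\label{LEMSPLIT}
If $M^\bullet$ is split, then $\theta^2\colon T_{a+2,b+2}\to T_{a,b}$ is zero for all $a\le b$.
\end{lemma}
\begin{proof}
Let $M^{-1}$ be the coaugmentation and $K_a:=\fib(M^{-1}\to\Tot_aM^\bullet)$. This is the total fiber of the cube $S\mapsto M^{|S|-1}$, $S\subset[a]$. Hence $K_{a+1}$ is the fiber of the morphism from $K_a$ to the corresponding object for the d\'ecalage $M^{\bullet+1}$. The extra degeneracies give a retraction of that morphism, so $K_{a+1}\to K_a$ is zero.

Now $T_{a,b}$ is the cofiber of $K_b\to K_a$. Thus $\theta$ belongs to a morphism of triangles whose other two components vanish. A composite of two such morphisms is zero.
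\end{proof}

\begin{proof}[Proof of Main Theorem \ref{MAINRIGHT}]
The implications $3\Rightarrow2\Rightarrow1$ are clear, and $1\Rightarrow4$ follows from (\ref{EQWEAK}) and Proposition~\ref{PROPTOWER}. Condition 4.\@ is stable under base change, so it remains to prove $4\Rightarrow2$.

Let $n=\nu(f)$. By (D2) and the dual of \cite[Corollary 4.7.5.3]{HA}, it suffices to show that $f^*$ is conservative and preserves the limit of every $M^\bullet$ for which $f^*M^\bullet$ is split. If $f^*M=0$, then $\mathrm{id}_M$ is a phantom by Lemma~\ref{LEMINDEX}, so $M=0$.

Let $f^*M^\bullet$ be split. Then $f^*\theta^2=0$ by Lemma~\ref{LEMSPLIT}. So
\[ \theta^{2n}\colon T_{a+2n,b+2n}\to T_{a,b} \]
is a phantom for all $a\le b$, by Lemma~\ref{LEMINDEX}. Put
\[ K_a:=\fib(\Tot M^\bullet\to\Tot_aM^\bullet)=\lim_bT_{a,b}. \]
For compact $P$ we have the Milnor sequence
\[ 0\to{\lim_b}^1\Hom(P[1],T_{a,b})\to\Hom(P,K_a)\to\lim_b\Hom(P,T_{a,b})\to0. \]
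The morphism $K_{a+2n}\to K_a$ is the limit of the $\theta^{2n}$, so it induces zero on both outer terms. Hence $K_{a+4n}\to K_a$ is a phantom for all $a$. The same is then true of $f^*K_{a+4n}\to f^*K_a$. Proposition~\ref{PROPTOWER} gives $\lim_af^*K_a=0$, which says that $f^*\Tot M^\bullet\cong\Tot f^*M^\bullet$.
\end{proof}

The homological counterpart is essentially known \cite{CS, Sch, HM24}. We include the argument for comparison.

\begin{theorem}[left]\label{THMLEFT}
Main Theorem \ref{MAINRIGHT} remains true with ``homological'' in place of ``cohomological'' and $\delta$ in place of $\nu$.
\end{theorem}
\begin{proof}
Assume weak homological descent. By (\ref{EQWEAK}) the identity of $\one$ vanishes in $\colim_n\Hom(I^{\otimes n},\one)$. So $\xi_n=0$ for some $n$.

Conversely let $\xi_n=0$. If $\varphi\colon E\to F$ satisfies $f^!\varphi=0$, then $\HOM(\A,\varphi)=0$, so $\varphi$ factors through $E\to\HOM(I,E)$. A composite of $n$ such morphisms factors through $\HOM(\xi_n,E)=0$. In particular $f^!$ is conservative.

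Now read the previous proof in the opposite category, with arbitrary objects in place of $P$ and zero morphisms in place of phantoms. It shows that $f^!$ preserves colimits of $f^!$-split simplicial objects. We conclude by \cite[Corollary 4.7.5.3]{HA}. The base change condition needed there follows from (D2) by passing to right adjoints.
\end{proof}

\begin{remark}
By Lemma~\ref{LEMINDEX}, the morphisms of cohomological descent are stable under composition and base change. They thus form the finest pre-topology with one-element covers for which $\D$ is a sheaf.
\end{remark}

\section{Descent for quasi-coherent complexes}\label{SECGEO}

In this section $\D=\D_{qc}$ and all schemes are qcqs. The base $X$ is an ordinary scheme, while $Y$ may be derived.

\subsection{Estimates for the indices}

\begin{lemma}\label{LEMDIM}
In an $\infty$-topos of homotopy dimension $\le d$, consider $d+1$ composable morphisms of sheaves of spectra, each of which is zero on all homotopy sheaves. Then their composite is zero on $\pi_0$ of global sections.
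\end{lemma}
\begin{proof}
A class in $\pi_0\Gamma(F)$ lifts to $\tau_{\ge0}F$. If it lifts to $\tau_{\ge j}F$, and $F\to F'$ is zero on $\pi_j$, then its image lifts to $\tau_{\ge j+1}F'$. Finally, $\pi_0\Gamma$ vanishes on $(d+1)$-connective sheaves \cite[\S7.2.1]{HTT}.
\end{proof}

\begin{lemma}\label{LEMEST}
\begin{enumerate}
\item Let $g\colon\coprod_{i=1}^rU_i\to X$ be a cover by quasi-compact open subschemes. Then $\delta(g)\le r$. If $X$ is Noetherian of dimension $\le d$, then also $\nu(g)\le d+1$.
\item A faithfully flat morphism of affine schemes has $\nu=1$.
\item Let $B$ be a filtered colimit of $A$-algebras $B_\lambda$. If every $\Spec B_\lambda\to\Spec A$ has $\nu\le n$, then so has $\Spec B\to\Spec A$.
\item Let $\Spec B\to\Spec A$ have $\nu\le n$, where $B$ may be derived. Let $J\subset A$ be an ideal and $a\in A$ an element whose image lies in $J\cdot\pi_0B$. Then $a^n\in J$.
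\end{enumerate}
\end{lemma}
\begin{proof}
1. Let $e_i$ be the fiber of $\OO_X\to j_{i*}\OO_{U_i}$. Then $\xi$ factors through each $e_i$, so $\xi_r$ factors through $e_1\otimes\dots\otimes e_r=0$. For the second claim, $M\otimes\xi$ is zero on cohomology sheaves for every $M$, since $g^*\xi=0$. The Zariski $\infty$-topos of $X$ has homotopy dimension $\le d$ \cite[\S7.2.4]{HTT}. Hence $H^0(M\otimes\xi_{d+1})=0$ by Lemma~\ref{LEMDIM}.

2. The map $H^0(M)\to H^0(M\otimes_AB)=H^0(M)\otimes_AB$ is injective, so $H^0(M\otimes\xi)=0$.

3. We have $I^{\otimes n}=\colim I_\lambda^{\otimes n}$, and a morphism from a compact object factors through one of the terms.

4. The element $a$ vanishes in $\pi_0$ of the derived ring $B\otimes_AA/J$. So multiplication by $a$ on $A/J$ is killed by the pull-back to $B$. By Lemma~\ref{LEMINDEX}, multiplication by $a^n$ on $A/J$ is a phantom, hence zero on $H^0$.
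\end{proof}

\begin{proposition}\label{PROPARC}
Over any base, a morphism of weak cohomological descent is an arc-cover.
\end{proposition}
\begin{proof}
By Main Theorem~\ref{MAINRIGHT} we have $\nu(f)<\infty$. Let $V$ be a valuation ring of rank $\le1$ over $X$, and let $\Spec B\to Y\times_X\Spec V$ be a finite affine open cover. By Lemmas \ref{LEMINDEX} and \ref{LEMEST}, the morphism $\Spec B\to\Spec V$ has $\nu=n<\infty$. In particular $B\ne0$, which settles the case where $V$ is a field.

Otherwise let $t\in V$ be a non-zero non-unit, and let $B'$ be $\pi_0B$ modulo its $t$-power torsion. Then $B'$ is flat over $V$. If $tB'\ne B'$, it is faithfully flat, and the required lift exists. If $tB'=B'$, then $t^m=t^{m+1}b$ in $\pi_0B$ for some $m$ and $b$. Hence $t^m\in t^k\pi_0B$ for all $k$. By Lemma~\ref{LEMEST},~4.\@ we get $t^{mn}\in t^kV$ for all $k$, a contradiction.
\end{proof}

\subsection{Left and right}

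\begin{theorem}\label{THMLR}
Let $X$ be Noetherian of finite dimension $d$ and covered by $r$ affine open subschemes. Then every $f\colon Y\to X$ satisfies
\[ \delta(f)\le r(d+1)\,\nu(f). \]
In particular, cohomological and homological descent are equivalent over $X$.
\end{theorem}
\begin{proof}
By Lemma~\ref{LEMINDEX},~3.\@ and Lemma~\ref{LEMEST},~1.\@ it suffices to treat $X=\Spec A$ and $r=1$. If $\nu(f)=n$, then $\xi_{n(d+1)}$ is a composite of $d+1$ phantoms with target $A$. We show that any such composite vanishes.

Say that $F\in\D(A)$ has level $\le k$ if $\Hom(\varphi,F)=0$ for every composite $\varphi$ of $k$ phantoms. Levels are preserved by shifts and retracts. An extension of objects of levels $\le k$ and $\le l$ has level $\le k+l$. For a module $N$ put $N^\vee:=\Hom_{\mathbb Z}(N,\mathbb Q/\mathbb Z)$. Since $\Hom(E,N^\vee)=H^0(E\otimes N)^\vee$, the module $N^\vee$ has level $\le1$. The same formula shows that $\Ext^{j}(F,N^\vee)=0$ for $F$ flat and $j>0$.

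Define modules $F^i$ by $F^0:=A$ and the exact sequences
\[ 0\to F^i\to(F^i)^{\vee\vee}\to F^{i+1}\to0. \]
These sequences are pure, and over a Noetherian ring the double dual of a flat module is flat. So all $F^i$ are flat. Flat $A$-modules have projective dimension $\le d$ \cite[II.3.2]{RG71}. Dimension shifting therefore gives
\[ \Ext^1(F^{d+1},F^d)\cong\Ext^{d+1}(F^{d+1},F^0)=0. \]
Thus $F^d$ is a retract of $(F^d)^{\vee\vee}$ and has level $\le1$. By descending induction $F^i$ has level $\le d+1-i$. Take $i=0$.
\end{proof}

\subsection{Quasi-excellent schemes}

\begin{para}\label{PARINPUT}
We use the following four theorems.
\begin{itemize}
\item[(R)] Every $h$-cover of a Noetherian scheme $X$ is refined by a composite $U\to Z\to X$, where $Z\to X$ is proper surjective and $U\to Z$ is a finite Zariski cover \cite[Theorem 3.12]{Ryd10}.
\item[(B)] If $A$ is a regular ring and $Z\to\Spec A$ is proper surjective, then $A\to R\Gamma(Z,\OO_Z)$ has a retraction in $\D(A)$ \cite{Bha18}.
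\item[(BS)] An $h$-cover of a Noetherian scheme has $\delta<\infty$ \cite[Proposition 11.25]{BS17}.
\item[(G)] A quasi-excellent scheme has an $h$-cover by a regular scheme (Gabber, \cite[Expos\'e VII, Th\'eor\`eme 1.1]{ILO14}).
\end{itemize}
\end{para}

\begin{proposition}\label{PROPREG}
Let $A$ be a regular ring of dimension $\le d$. Then every $v$-cover $f\colon Y\to\Spec A$ satisfies $\nu(f)\le d+1$.
\end{proposition}
\begin{proof}
We may assume that $A$ is a domain. By Lemma~\ref{LEMINDEX},~3.\@ it suffices to bound the index of a refinement of $f$. So we may assume that $Y=\Spec B$ for an ordinary ring $B$. Each subalgebra of finite type of $B$ defines an $h$-cover. By Lemma~\ref{LEMEST},~3.\@ we may thus assume that $f$ is an $h$-cover, and by (R) that it is of the form $U\to Z\to\Spec A$.

Replace $Z$ by the closure of a closed point of its generic fiber, and restrict $U$ accordingly. Then $Z$ is still proper and surjective over $\Spec A$. It is now integral and generically finite over $\Spec A$, so $\dim Z\le d$. By (B) the morphism $Z\to\Spec A$ has $\nu=1$. By Lemma~\ref{LEMEST},~1.\@ the morphism $U\to Z$ has $\nu\le d+1$. Conclude by Lemma~\ref{LEMINDEX},~3.
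\end{proof}

\begin{maintheorem}\label{MAINEXC}
Let $X$ be quasi-excellent of finite dimension, or of finite type over a Noetherian local ring. There is an integer $N$, depending only on $X$, such that for every $f\colon Y\to X$ the following are equivalent:
\begin{enumerate}
\item $f$ is universally submersive.
\item $f$ is of weak cohomological descent.
\item $f$ is of weak homological descent.
\item Every base change of $f$ is of strong cohomological and of strong homological descent.
\item $\delta(f)\le N$.
\end{enumerate}
\end{maintheorem}
\begin{proof}
The implications $5\Rightarrow4\Rightarrow3\Rightarrow2$ follow from \ref{MAINRIGHT} and \ref{THMLEFT}, since $\nu\le\delta$. Proposition~\ref{PROPARC} gives $2\Rightarrow1$. By Theorem~\ref{THMLR} it remains to bound $\nu(f)$ uniformly for all $v$-covers $f$.

Let $X$ be quasi-excellent. By (G) there is an $h$-cover $g\colon X'\to X$ with $X'$ regular. We may take $X'$ affine, and it has finite dimension. By (BS) we have $\nu(g)<\infty$. The base change $f'$ of $f$ along $g$ is a $v$-cover of $X'$, and $gf'$ factors through $f$. By Lemma~\ref{LEMINDEX},~3.\@ and Proposition~\ref{PROPREG},
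\[ \nu(f)\le\nu(gf')\le\nu(g)\,(\dim X'+1). \]

If $X$ is of finite type over a Noetherian local ring $R$, let $g\colon X'\to X$ be the base change of $\Spec\widehat R\to\Spec R$. Then $\nu(g)=1$ by Lemma~\ref{LEMEST},~2., and $X'$ is excellent of finite dimension. Hence $\nu(f)\le\nu(f')$ is bounded by the first case.
\end{proof}

\begin{corollary}
Let $X$ be as in Main Theorem \ref{MAINEXC}.
\begin{enumerate}
\item If $X=\Spec A$, then every $v$-cover $A\to B$ is descendable of index $\le N$, and presentable stable $A$-linear $\infty$-categories descend along it. This applies to every injective integral homomorphism, in particular to the absolute integral closure of a domain.
\item Let $\mathcal X$ be an algebraic stack locally of finite type over $X$. Every universally submersive morphism $\mathcal Y\to\mathcal X$ that is representable by qcqs schemes is of strong cohomological descent.
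\end{enumerate}
\end{corollary}
\begin{proof}
1. Linear categories descend along descendable maps by \cite[\S3]{Mat16} or \cite[Appendix D.3]{SAG}.

2. The categories $\D(\mathcal X)$ and $\D(\mathcal Y_n)$ are the limits of $\D(T)$ and $\D(\mathcal Y_n\times_{\mathcal X}T)$, taken over the affine schemes $T$ smooth over $\mathcal X$. The theorem applies to each $T$, and limits commute with limits.
\end{proof}

\subsection{Perfect schemes}

The {\bf valuative dimension} of $X$ is the supremum of the ranks of those valuation rings of residue fields of $X$ that have a center on $X$.

\begin{maintheorem}\label{MAINPERF}
Let $X$ be a perfect $\mathbb F_p$-scheme of finite valuative dimension $d$. Then $f\colon Y\to X$ is of weak, or equivalently strong, cohomological descent if and only if it is an arc-cover. If $X$ is affine, every arc-cover satisfies $\nu(f)\le2(d+1)$.
\end{maintheorem}

\begin{lemma}\label{LEMVAL}
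An arc-cover of the spectrum of a valuation ring $V$ of finite rank has $\nu\le2$.
\end{lemma}
\begin{proof}
In rank $\le1$ the cover is refined by a faithfully flat morphism of affine schemes, so $\nu=1$. In general let $\pp_0\subset\dots\subset\pp_r$ be the primes of $V$, with $r\ge2$, and put $V_i:=V_{\pp_i}/\pp_{i-1}V_{\pp_i}$. These are valuation rings of rank one. The identities $V=V_\pp\times_{\kappa(\pp)}V/\pp$ give by induction an exact sequence
\[ 0\to V\to\prod_{i=1}^rV_i\to\prod_{i=1}^{r-1}\kappa(\pp_i)\to0. \]
For the morphism $\coprod\Spec V_i\to\Spec V$ the object $I$ is therefore a shift of a module over $\A=\prod V_i$. Hence $\xi\otimes I=0$, and this morphism has $\delta\le2$. Now apply the case of rank one and Lemma~\ref{LEMINDEX},~3.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{MAINPERF}]
By \ref{MAINRIGHT}, \ref{PROPARC} and \ref{LEMEST},~1.\@ it suffices to prove the last assertion. So let $X=\Spec A$ and let $f$ be an arc-cover.

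We use three facts about the cdh-topology on finitely presented $A$-schemes.
\begin{itemize}
\item Its $\infty$-topos has homotopy dimension $\le d$ \cite[\S2.4]{EHIK21}.
\item The Henselian valuation rings over $A$ give a conservative family of points for sheaves of sets \cite{GK15}, \cite[\S2]{EHIK21}.
\item The presheaf $U\mapsto R\Gamma(U_\perf,\OO)$ is a cdh-sheaf; it even satisfies $v$-descent \cite[\S4]{BS17}.
\end{itemize}
Being a cdh-sheaf means sending $\emptyset$ to zero and certain squares to Cartesian squares. Hence, for every $E\in\D(A)$, the presheaf
\[ F_E(U):=E\otimes_AR\Gamma(U_\perf,\OO) \]
is a cdh-sheaf. Its global sections are $E$, because $A$ is perfect. Its stalk at a Henselian valuation ring $W$ is $E\otimes_AW_\perf$.

Let $\kappa$ be the residue field of $X$ at the image of the generic point of $\Spec W$, and put $V:=W\cap\kappa$. This is a valuation ring of rank $\le d$, and $A\to W_\perf$ factors through it. By Lemma~\ref{LEMVAL}, the pull-back of $\xi_2$ to $V$, and hence to $W_\perf$, is a phantom. Therefore $F_{E\otimes I^{\otimes2}}\to F_E$ is zero on all homotopy sheaves, for every $E$. Lemma~\ref{LEMDIM} now gives $H^0(M\otimes\xi_{2(d+1)})=0$ for all $M$.
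\end{proof}

\begin{remark}
This theorem has no homological counterpart. Boolean rings are perfect of valuative dimension zero, and there are faithfully flat maps between them with $\delta=\infty$ \cite{Aok24, Zel24}.
\end{remark}

\subsection{The hypotheses on the base}

\begin{example}[Infinite dimension]\label{EXDIM}
\emph{Every Noetherian ring $A$ of infinite dimension has a $v$-cover which is not of weak cohomological descent.}

For each $n\ge2$ choose a prime $\pp$ of height $n$, and elements $x_1,\dots,x_n\in A$ that form a system of parameters of $A_\pp$. Put
\[ B_n:=A/(x_1,\dots,x_n)\times\prod_{i=1}^nA\Big[\frac{x_1}{x_i},\dots,\frac{x_n}{x_i}\Big]. \]
Every homomorphism from $A$ to a valuation ring extends to $B_n$. So the ordinary tensor product $B$ of all the $B_n$ over $A$ is a $v$-cover.

The element $a=x_1\cdots x_n$ lies in $JB_n$ for $J=(x_1^n,\dots,x_n^n)$. On the other hand $a^{n-1}\notin J$, by the monomial theorem \cite{Hoc73a, And18}. Lemma~\ref{LEMEST},~4.\@ shows that the index $\nu$ of $A\to B$ is at least $n$, for every $n$.

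The same argument applies to the perfection of $\mathbb F_p[x_1,x_2,\dots]$ and the perfections of the $B_n$. Hence $\D_{qc}$ is not a $v$-sheaf on all perfect schemes.
\end{example}

\begin{example}[A non-excellent curve]\label{EXHOCHSTER}
Let $k$ be a field. Let $A$ be the localization of $k[x_n^n,x_n^{n+1}\mid n\ge2]$ at the complement of the union of the primes $(x_n^n,x_n^{n+1})$. By \cite{Hoc73b}, $A$ is a Noetherian domain of dimension one. Its local rings at the closed points are the rings $K_n[x_n^n,x_n^{n+1}]$ localized at the origin, for suitable fields $K_n$.

The normalization $A\to B$ is a $v$-cover, and $x_n^{n+1}\in x_n^nB$. If $(x_n^{n+1})^m\in x_n^nA$, then $m(n+1)-n$ lies in the monoid generated by $n$ and $n+1$. This forces $m\ge n$. By Lemma~\ref{LEMEST},~4.\@ the normalization has $\nu=\infty$, so it is not of weak cohomological descent.
\end{example}

\section{Ordinary fiber products}\label{SECORD}

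\subsection{Pure morphisms}

Let $A\to B$ be a homomorphism of ordinary rings. In this section $B^n$ denotes the \emph{ordinary} $(n+1)$-fold tensor power of $B$ over $A$, and derived tensor products are written $\otimes^L$. Base change fails for the resulting \v{C}ech nerve, so section~\ref{SECNIL} does not apply. We write $\D^-$ for the complexes whose cohomology is bounded above.

\begin{theorem}\label{THMPURE}
The following are equivalent, where conditions 2.--4.\@ are required after every ordinary base change $A\to A'$:
\begin{enumerate}
\item $A\to B$ is pure.
\item $M\cong\Tot(M\otimes^L_AB^\bullet)$ for all $M\in\D(A)$.
\item $\D^-(A)\to\lim\D^-(B^\bullet)$ is an equivalence.
\item $\Perf(A)\to\lim\Perf(B^\bullet)$ is an equivalence.
\end{enumerate}
\end{theorem}
\begin{proof}
Each of 2.--4.\@ implies that $A'\to A'\otimes_AB$ is injective. Taking $A'=A\oplus E$ for an arbitrary module $E$ gives 1.

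Assume 1. Purity is stable under base change, so we may take $A'=A$. The map $A\to B$ is a filtered colimit of split monomorphisms of modules $A\to B_\lambda$. Hence $B^\bullet\to B^\bullet\otimes_AB=B^{\bullet+1}$ is a filtered colimit of split monomorphisms of cosimplicial $B^\bullet$-modules. For $N^\bullet\in\lim\D(B^\bullet)$, the morphism
\[ N^\bullet\to N^\bullet\otimes^L_{B^\bullet}B^{\bullet+1}\cong N^{\bullet+1} \]
is thus a filtered colimit of split monomorphisms of cosimplicial objects of $\D(A)$. So for each $t$ the cohomology of the cochain complex $H^t(N^\bullet)$ injects into that of $H^t(N^{\bullet+1})$. The d\'ecalage is split, so the latter vanishes in positive degrees. The spectral sequence of the totalization is therefore concentrated on one line from $E_2$ on. It converges and yields
\begin{equation}\label{EQEQUALIZER}
H^t(\Tot N^\bullet)=\ker\big(H^t(N^0)\rightrightarrows H^t(N^1)\big).
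\end{equation}
For $N^\bullet=M\otimes^L_AB^\bullet$ the same argument applies to the coaugmented objects. It shows that $0\to H^t(M)\to H^t(N^\bullet)$ is exact, which proves 2.

Now let $N^0$ be bounded above. By (\ref{EQEQUALIZER}), $M:=\Tot N^\bullet$ is bounded above. The cofiber $C^\bullet$ of the counit $M\otimes^L_AB^\bullet\to N^\bullet$ is then bounded above, and $\Tot C^\bullet=0$ by 2. Suppose that $C^\bullet\ne0$, and let $t$ be maximal with $H^t(C^0)\ne0$. Top cohomology commutes with pull-back, so $H^t(C^\bullet)$ is a non-zero descent datum of modules. By (\ref{EQEQUALIZER}) its module of invariants is zero. This contradicts Olivier's theorem that pure maps are of effective descent for modules \cite{Oli70, Mes00}. Hence 3.\@ holds.

The equivalence in 3.\@ is symmetric monoidal. Passing to dualizable objects gives 4.
\end{proof}

\subsection{Weak descent without strong descent}

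\begin{example}\label{EXPERIODIC}
Let $k$ be a field, $B=k[x,y]$ and $A=k[x^2,xy,y^2]$. Then $A$ is a direct summand of $B$, so weak descent holds for all unbounded complexes by Theorem~\ref{THMPURE}. \emph{Nevertheless $\D(A)\to\lim\D(B^\bullet)$ is not an equivalence.}

Let $P$ be the $2$-periodic complex with terms $A^2$ and differentials
\[ \begin{pmatrix}x^2&xy\\xy&y^2\end{pmatrix},\qquad\begin{pmatrix}y^2&-xy\\-xy&x^2\end{pmatrix}. \]
It is acyclic, since it comes from a matrix factorization of the equation $uw-v^2$ of $A$. Put $N^n:=P\otimes_AB^n$, with the ordinary tensor product.

The ring $B$ has finite global dimension, so the complex of free modules $N^0$ is K-flat over $B$. Each $N^n$ is a base change of $N^0$ and is therefore K-flat over $B^n$. Hence $N^\bullet$ is an object of $\lim\D(B^\bullet)$. It is non-zero, because $N^0\otimes^L_Bk=P\otimes_Ak$ has zero differentials.

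On the other hand, an $A$-linear retraction $B\to A$ splits the coaugmented cosimplicial module $A\to B^\bullet$. So $\Tot N^\bullet\cong P\cong0$. By weak descent, $N^\bullet$ does not come from $\D(A)$.

With derived fiber products, the same morphism is of strong descent by Main Theorem~\ref{MAINEXC}.
\end{example}

\end{document}
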